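\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{THEOREMI}{Theorem~\ref{thm:borel}}
\newtheorem*{THEOREMII}{Theorem~\ref{thm:bernoulli}}
\newtheorem*{THEOREMIII}{Theorem~\ref{thm:isomorphism}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Tcal}{\mathcal{T}}
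\newcommand{\Wcal}{\mathcal{W}}
\DeclareMathOperator{\Free}{Free}

\title{An aperiodic set of Wang tiles with the ergodic theory of a full shift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that matching rules which exclude every periodic tiling need not create
any long-range order. We construct an aperiodic set of Wang tiles whose measure
of maximal entropy is unique and isomorphic to a Bernoulli shift. Moreover, after
removing sets that are null for all invariant measures, its space of tilings is
Borel isomorphic to the space of all non-periodic configurations on 64 symbols.
Finally, a Borel action of $\Z^2$ admits an equivariant Borel tiling by these
tiles if and only if it is free.

The tiles are obtained by bending the stripes of Ammann's 16 Wang tiles with the
height functions of two proper 3-colorings of the square lattice.
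\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A finite set $\Tcal$ of Wang tiles is \emph{aperiodic} if the set $\Omega_\Tcal$
of its valid tilings is non-empty and no tiling in it has a non-zero period.
Since Berger's first example \cite{Ber66}, such sets have served as the basic
model of how local rules produce global order \cite{BG13}. The usual proofs of
non-periodicity exhibit this order. They find, in every tiling, a rigid structure
that cannot be periodic. It may be a hierarchy of supertiles, or the sequence of
multipliers attached to the rows in Kari's tilings \cite{Kar96}. In the recent
work of Kari, Labb\'e and Mostert \cite{KLM26}, it consists of two families of
straight stripes, whose densities are forced to be irrational by a pair of
quadratic equations.

Each of these structures is a non-trivial factor of zero entropy. It is present
for every invariant measure, even when the tilings have positive entropy as
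Kari's do \cite{DGG17}. There are also tile sets without discrete spectrum, built
by Berend and Radin \cite{BR93} in their search for chaotic tilings using the
theorem of Mozes \cite{Moz89}, but these come from substitutions and are again
hierarchical. This leads to the following question.

\begin{question}\label{q:main}
Which order is forced by aperiodicity itself? Must a random tiling by an
aperiodic set of Wang tiles have a deterministic part?
\end{question}

In this article, we answer that, as far as invariant measures can detect,
aperiodicity forces nothing except the absence of periods. The three theorems
below hold for one explicit set $\Tcal$ of Wang tiles, which is defined and shown
to be aperiodic in Section~\ref{sec:tiles}. We start from the set of 16 Ammann
tiles, the guiding example of \cite{KLM26}, and we let its stripes bend.

\subsection*{A local rule that characterizes freeness}

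If an action of $\Z^2$ can be mapped equivariantly to an aperiodic Wang shift,
then it is free. For our tile set, there is no other restriction.

\newcommand\StatementI{A Borel action of $\Z^2$ on a standard Borel space admits
an equivariant Borel map to $\Omega_\Tcal$ if and only if it is free.}
\begin{maintheorem}\label{thm:borel}\StatementI\end{maintheorem}

Seward and Tucker-Drob proved that every free Borel action of a countably
infinite group maps to the free part of the 2-shift \cite{ST16}.
Theorem~\ref{thm:borel} says that, for $\Z^2$, the target can be defined by
finitely many local rules. One cannot ask for continuous maps: a Wang shift which
receives a continuous equivariant map from the free part of the 2-shift contains
a periodic tiling, see \cite{GJKS25} and \cite[\S9.6]{CT26}.

\subsection*{The typical tiling has no order}

The natural notion of a random tiling is given by the measures of maximal
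entropy. They describe the local statistics of a large patch chosen uniformly
among those that occur in tilings.

\newcommand\StatementII{The Wang shift $\Omega_\Tcal$ has topological entropy
$\log 64$. It has a unique measure of maximal entropy, and this measure is
isomorphic to a Bernoulli shift.}
\begin{maintheorem}\label{thm:bernoulli}\StatementII\end{maintheorem}

Thus a typical tiling is an invertible recoding of independent random variables.
It has no non-trivial factor of zero entropy, it is mixing of all orders, and it
has no Bragg peaks other than those of the lattice $\Z^2$. To our knowledge, no
aperiodic set of Wang tiles in the plane was known to carry even one invariant
measure without a non-trivial factor of zero entropy.

\subsection*{The tilings form a full shift without its periodic points}

Following Hochman \cite{Hoc13}, we call a Borel subset of a system \emph{null} if
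it has measure zero for every invariant probability measure. Two systems are
\emph{almost Borel isomorphic} if, after an invariant null set is removed from
each, there is an equivariant Borel bijection between them. Such a bijection
identifies all the invariant measures at once. Our main result is the following.

\newcommand\StatementIII{The Wang shift $\Omega_\Tcal$ is almost Borel isomorphic
to the set of non-periodic configurations in $\{0,\dots,63\}^{\Z^2}$. Up to
isomorphism, its ergodic invariant measures are exactly the free ergodic actions
of $\Z^2$ of entropy less than $\log 64$, together with the Bernoulli shift of
entropy $\log 64$.}
\begin{maintheorem}\label{thm:isomorphism}\StatementIII\end{maintheorem}

Shifts of finite type which model all free ergodic actions of smaller entropy
were found by Robinson and \c{S}ahin \cite{RS01}, under a hypothesis on periodic
points, and by Chandgotia and Meyerovitch \cite{CM21}, whose examples (colorings,
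dimers) also have periodic points. Theorem~\ref{thm:isomorphism} shows that
periodic points are not needed. The corresponding topological statement is false,
since a strongly irreducible Wang shift has periodic tilings \cite{Lig03}.

\subsection*{Related constructions}

Several ideas used here come from earlier work. Gangloff and Sablik distorted
aperiodic tilings in order to obtain linear block gluing \cite{GS21}. Hoffman
used the height function of domino tilings to drive a skew product inside a shift
of finite type \cite{Hof11}. The reparametrization of orbits in
Section~\ref{sec:borel} is in the spirit of Rudolph \cite{Rud79} and Slutsky
\cite{Slu23}, and it uses a marker argument of Boykin and Jackson \cite{BJ07}.
The coding in Section~\ref{sec:isomorphism} follows the usual pattern of
Krieger's generator theorem. The deep results on which we rely, due to Labb\'e,
Lieb, Ray and Spinka, and Kammeyer, are stated in Section~\ref{sec:prelim}.

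\subsection*{Structure of the article}

Section~\ref{sec:prelim} contains the notation and the cited results. In
Section~\ref{sec:tiles}, we define the tile set. We prove
Theorem~\ref{thm:borel} in Section~\ref{sec:borel}, Theorem~\ref{thm:bernoulli}
in Section~\ref{sec:mme} and Theorem~\ref{thm:isomorphism} in
Section~\ref{sec:isomorphism}. Section~\ref{sec:open} lists some questions that
remain open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Dynamical systems and subshifts}

For $v=(v_1,v_2)$, let $|v|=\max(|v_1|,|v_2|)$ and $|v|_1=|v_1|+|v_2|$. We put
\[
B_n=\{v\in\Z^2:|v|\le n\},\qquad
\partial B_n=\{v\in\Z^2:|v|=n\},\qquad
\Lambda_n=\{0,\dots,n-1\}^2 .
\]
We write $\T=\R/\Z$ and $\ee(t)=\exp(2\pi it)$. All actions are Borel actions of
$\Z^2$ on standard Borel spaces, and all measures are probability measures. A
\emph{cocycle} of an action on $Z$ is a function $r$ on $Z\times\Z^2$ such that
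$r(z,u+v)=r(z,u)+r(u\cdot z,v)$.

For a finite alphabet $\Acal$, the shift acts on $\Acal^{\Z^2}$ by
$(\sigma^vx)_u=x_{u+v}$. The set of configurations without non-zero period is
denoted by $\Free(\Acal)$. Every subshift of finite type (SFT) is topologically
conjugate to a Wang shift, by a higher block recoding.

We use the following classical facts about $\Z^2$-actions \cite{KW72,OW87}:
Rokhlin's lemma, the Shannon--McMillan theorem, the existence of a finite
generator for free ergodic actions of finite entropy, and Ornstein's theorems
that a factor of a Bernoulli action is Bernoulli and that Bernoulli actions of
equal entropy are isomorphic. We also use that a measure of maximal entropy of a
nearest neighbor SFT has the \emph{Gibbs property}: given the configuration
outside a finite set, all admissible fillings of that set are equally likely
\cite{BS94}.

An action is \emph{weakly mixing} if its only eigenfunctions in $L^2$ are the
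constants. The next result extends a theorem of Rudolph \cite{Rud78}.

\begin{theorem}[Kammeyer \cite{Kam92}]\label{thm:kammeyer}
A weakly mixing compact group extension of a Bernoulli action of $\Z^2$ is
Bernoulli.
\end{theorem}

\subsection{The Ammann Wang shift}

Let $\alpha=(\sqrt5-1)/2$, and let $\Omega$ be the first metallic mean Wang
shift, which is equivalent to the one defined by the 16 Ammann tiles.

\begin{theorem}[Labb\'e \cite{Lab25a}, {\cite[Theorem C]{Lab25b}}]\label{thm:labbe}
The Wang shift $\Omega$ is aperiodic and minimal. There is a map
$\textsc{Tile}$ from $\T^2$ to the set of tiles, locally constant outside
finitely many segments, such that for every $t\in\T^2$ the configuration
$s(t):v\mapsto\textsc{Tile}(t+\alpha v)$ belongs to $\Omega$.
\end{theorem}

A short arithmetic proof of the non-periodicity is given in \cite{KLM26}. The map
$s$ is Borel and satisfies $s(t+\alpha v)=\sigma^vs(t)$. Let
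$\Gamma\subset\T^2\times\Omega$ be the closure of its graph.

\begin{lemma}\label{lem:Gamma}
The set $\Gamma$ projects onto $\Omega$, and its fiber over Haar-almost every $t$
is $\{s(t)\}$. The topological entropy of $\Omega$ is zero.
\end{lemma}

\begin{proof}
The projection is closed, invariant and non-empty, so it equals $\Omega$. The map
$s$ is continuous at every $t$ such that $t+\alpha\Z^2$ avoids the segments,
which gives the second claim. An invariant measure on $\Omega$ lifts to an
invariant measure on $\Gamma$, whose projection to $\T^2$ is the Haar measure.
It is therefore a factor of a rotation and has zero entropy. The variational
principle gives the last claim.
\end{proof}

\subsection{Proper 3-colorings and height functions}

Let $Y\subset(\Z/3\Z)^{\Z^2}$ be the SFT of colorings in which adjacent sites
have different colors. A \emph{height function} is an integer-valued function
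whose values at adjacent sites differ by exactly $1$. For every $y\in Y$, there
is a unique height function $h(y,\cdot)$ on $\Z^2$ such that
\[
h(y,0)=0\qquad\text{and}\qquad h(y,v)\equiv y_v-y_0 \pmod 3 .
\]
The function $h$ is a cocycle. The following statement is
\cite[Theorem 1.1]{RS23} together with the remarks in \cite[\S1--2]{RS23}. The
value of the entropy is due to Lieb \cite{Lie67}, and the uniqueness rests on
\cite{She05,CPST21}.

\begin{theorem}[Lieb; Ray and Spinka]\label{thm:colorings}
The topological entropy of $Y$ is $\eta=\frac32\log\frac43$. There is a unique
measure of maximal entropy $\mu$ on $Y$. It is Bernoulli, and its tail
$\bigcap_n\sigma(y_v:|v|\ge n)$ is trivial.
\end{theorem}

By uniqueness, $\mu$ is invariant under the permutations of the colors.

\section{Wang tiles with bent stripes}\label{sec:tiles}

For $y=(y^1,y^2)\in Y^2$, define the cocycle
\[
\Phi(y,v)=3v+\big(h(y^1,v),\,h(y^2,v)\big)\in\Z^2 .
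\]
Let $L=\{0,\dots,26\}^{\Z^2}$. We let $\Z^2$ act on
$X=Y^2\times L\times\Omega$ by
\begin{equation}\label{eq:action}
v\cdot(y,w,x)=\big(\sigma^vy,\ \sigma^vw,\ \sigma^{\Phi(y,v)}x\big).
\end{equation}
In words, the site $v$ sees the Ammann tiling $x$ around the position
$\Phi(y,v)$. The vertical and horizontal stripes of $x$ are thus drawn along the
level curves of the two coordinates of $\Phi$. The number of letters in $L$ is
chosen so that
\begin{equation}\label{eq:64}
2\eta+\log 27=3\log\tfrac43+3\log 3=\log 64 .
\end{equation}

\begin{proposition}\label{prop:wang}
The system $X$ is topologically conjugate to the Wang shift $\Omega_\Tcal$ of an
aperiodic set $\Tcal$ of Wang tiles.
\end{proposition}

\begin{proof}
Fix $y$, and write $\Phi(v)=\Phi(y,v)=3v+H(v)$. The map $H$ is $2$-Lipschitz for
the norm $|\cdot|$, so
\begin{equation}\label{eq:bilipschitz}
|u-v|\le|\Phi(u)-\Phi(v)|\le5|u-v| .
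\end{equation}
Extend $H$, one coordinate at a time, to a $2$-Lipschitz map of $\R^2$. For
$p\in\Z^2$, the contraction $\xi\mapsto(p-H(\xi))/3$ has a fixed point $\xi$. If
$v$ is a nearest lattice point to $\xi$, then $|\Phi(v)-p|\le5/2$. Hence the
squares $\Phi(v)+B_2$ cover $\Z^2$.

To a point $(y,w,x)$, associate the configuration whose symbol at $v$ is
$(y^1_v,y^2_v,w_v,P_v)$, where $P_v=(\sigma^{\Phi(v)}x)|_{B_3}$. This map is
continuous and equivariant, and it is injective by the covering property. Its
image satisfies the following conditions:
\begin{itemize}
\item $y^1$ and $y^2$ are proper colorings;
\item each $P_v$ obeys the matching rules of $\Omega$;
\item $P_u(p)=P_v(q)$ whenever $p,q\in B_3$ and $\Phi(u)+p=\Phi(v)+q$.
\end{itemize}
In the third condition, $|u-v|\le6$ by \eqref{eq:bilipschitz}, and
$\Phi(u)-\Phi(v)$ can be read from the colors along a shortest path from $v$ to
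$u$. So the three conditions are local. Conversely, if they hold, the patches
$P_v$ assemble into a configuration $x$ on $\Z^2$. Any two adjacent sites lie in
a common square $\Phi(v)+B_3$, so $x\in\Omega$. Thus $X$ is conjugate to a
non-empty SFT, and therefore to a Wang shift.

If $v$ fixes $(y,w,x)$, then $\Phi(v)$ is a period of $x$. So $\Phi(v)=0$, and
$v=0$ by \eqref{eq:bilipschitz}.
\end{proof}

From now on we identify $\Omega_\Tcal$ with $X$. We also use the group extension
\[
\widehat X=Y^2\times\T^2,\qquad v\cdot(y,t)=\big(\sigma^vy,\ t+\alpha\Phi(y,v)\big),
\]
and the equivariant Borel map
\begin{equation}\label{eq:cover}
\widehat X\times L\to X,\qquad (y,t,w)\mapsto(y,w,s(t)).
\end{equation}

\section{Tiling the orbits of a free action}\label{sec:borel}

In this section, $\Z^2$ acts freely on a standard Borel space $Z$. If
$z=v\cdot z'$, we write $z-z'=v$ and $d(z,z')=|v|$. Points of different orbits
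are at infinite distance.

In general there is no equivariant map from $Z$ to a rotation of a torus. We show
that there is one as soon as the rotation may be corrected by an arbitrarily slow
drift along a dense line.

\subsection{Markers}

The following lemma is a form of the argument of Boykin and Jackson \cite{BJ07}.

\begin{lemma}\label{lem:markers}
Let $(W_n)_{n\ge1}$ be positive integers tending to infinity. There are Borel
sets $A_n\subset Z$ such that distinct points of $A_n$ are at distance more than
$20W_n$, and such that every $z\in Z$ satisfies $d(z,A_n)\le2W_n$ for infinitely
many $n$.
\end{lemma}

\begin{proof}
A Borel graph of degree less than $D$ has a Borel maximal independent set and a
proper Borel coloring with $D$ colors \cite{KST99}. So there is a maximal Borel
set $N_n$ whose points are at distance more than $W_n$ from each other. We have
$d(z,N_n)\le W_n$ for all $z$. The graph joining the points of $N_n$ at distance
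at most $20W_n$ has degree less than $41^2$. Color it properly, with color
classes $N_{n,1},\dots,N_{n,41^2}$. The set of $j$ such that
\[
\liminf_{n\to\infty} d(z,N_{n,j})/W_n\le1
\]
is non-empty and depends only on the orbit of $z$. Let $j(z)$ be its least
element, and take $A_n=\{z:z\in N_{n,j(z)}\}$.
\end{proof}

\subsection{A slow drift along a dense line}

\begin{proposition}\label{prop:drift}
Let $G$ be a torus, $\psi:\R\to G$ a continuous homomorphism with dense image,
$\ell:\Z^2\to G$ a homomorphism, and $0<\varepsilon\le1$. There are a Borel map
$g:Z\to G$ and a Borel cocycle $r:Z\times\Z^2\to\R$ such that, for all $z$ and
$v$,
\[
g(v\cdot z)=g(z)+\ell(v)+\psi(r(z,v))
\qquad\text{and}\qquad |r(z,v)|\le\varepsilon|v| .
\]
\end{proposition}

\begin{proof}
Let $\|\cdot\|$ be the distance to $0$ for a flat metric on $G$, scaled so that
$\|\psi(t)\|\le|t|$. For $n\ge1$, choose a finite set $S_n\subset[0,\infty)$ such
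that $\psi(S_n)$ is $2^{-n}$-dense. Put $W_0=1$, and choose integers $W_n$ with
\begin{equation}\label{eq:scales}
W_n\ge100\,W_{n-1}\qquad\text{and}\qquad
\frac{\max S_n}{W_n}\le\frac{\varepsilon2^{-n}}{W_{n-1}} .
\end{equation}
Let $A_n$ be given by Lemma~\ref{lem:markers}. A \emph{marker of level $n$} is a
pair $(n,a)$ with $a\in A_n$. Its \emph{parent} is $(m,b)$, where $m>n$ is least
such that $d(a,A_m)\le3W_m$, and $b$ is the unique point of $A_m$ with
$d(a,b)\le3W_m$.

We are going to choose an amplitude $c(n,a)\in S_n$ for each marker, and to put
\[
\rho_n(z)=\sum_{a\in A_n}c(n,a)\,\beta\big(d(z,a)/W_n\big),
\qquad\text{where }\beta(t)=\min\big(1,\max(0,6-t)\big).
\]
The terms of this sum are non-negative and have disjoint supports. By
\eqref{eq:scales}, the function $\rho_n$ is Lipschitz with constant
$\varepsilon2^{-n}/W_{n-1}$, whatever the amplitudes are. For a marker $(n,a)$
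with parent $(m,b)$, we define $c(n,a)$ as the least element of $S_n$ such that
\begin{equation}\label{eq:amplitude}
\Big\|\ell(a-b)+\psi\Big(c(n,a)+\sum_{n<j<m}\rho_j(a)\Big)\Big\|\le2^{-n}.
\end{equation}

This definition is recursive. The amplitude of $(n,a)$ depends on those of the
finitely many markers $(j,a')$ with $n<j<m$ and $d(a,a')\le6W_j$. To see that the
recursion terminates, let $(n_0,a_0),(n_1,a_1),\dots$ be a chain in which each
marker depends on the next. Then $d(a_0,a_i)\le7W_{n_i}$. Fix $M>n_0$ with
$d(a_0,A_M)\le2W_M$. If $n_i<M$, then $d(a_i,A_M)\le2W_M+7W_{M-1}\le3W_M$. So the
parent of $(n_i,a_i)$ has level at most $M$, and $n_{i+1}<M$. The levels increase
along the chain, so its length is less than $M$. Therefore the amplitudes are
well defined and Borel.

For a marker $(n,a)$ and a point $z$ in the orbit of $a$, let
\[
g_{n,a}(z)=\ell(z-a)+\psi\Big(\sum_{j<n}\rho_j(z)\Big).
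\]
If $(m,b)$ is the parent of $(n,a)$, then
$g_{m,b}(z)-g_{n,a}(z)=\ell(a-b)+\psi\big(\sum_{n\le j<m}\rho_j(z)\big)$. Suppose
that $d(z,a)\le5W_n$. Then $\rho_n(z)=c(n,a)$, and
$|\rho_j(z)-\rho_j(a)|\le5\cdot2^{-j}$ for $j>n$. So \eqref{eq:amplitude} gives
\begin{equation}\label{eq:cauchy}
\|g_{m,b}(z)-g_{n,a}(z)\|\le6\cdot2^{-n}.
\end{equation}

Now let $(n_i,a_i)_{i\ge0}$ be a \emph{line}, that is, a sequence in which each
marker is followed by its parent. We have $d(a_0,a_i)\le4W_{n_i}$. Hence every
$z$ in the same orbit satisfies $d(z,a_i)\le5W_{n_i}$ for large $i$, and
$g(z)=\lim_i g_{n_i,a_i}(z)$ exists by \eqref{eq:cauchy}.

The limit does not depend on the line. Indeed, take $M>n_0$ with
$d(z,a_0)\le W_{M-1}$ and such that $d(z,b)\le2W_M$ for some $b\in A_M$. The last
marker of the line whose level is less than $M$ lies within
$2W_M+5W_{M-1}\le3W_M$ of $b$, so its parent is $(M,b)$. There are arbitrarily
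large such $M$, so any two lines in an orbit eventually coincide. Thus $g$ is a
well-defined Borel map. The cocycle
\[
r(z,v)=\sum_{j\ge1}\big(\rho_j(v\cdot z)-\rho_j(z)\big)
\]
satisfies $|r(z,v)|\le\varepsilon|v|$. Passing to the limit in
$g_{n_i,a_i}(v\cdot z)-g_{n_i,a_i}(z)$ gives the required identity.
\end{proof}

\subsection{Rounding the drift to a height function}

\begin{corollary}\label{cor:flat}
For every $N\ge1$, there is an equivariant Borel map $z\mapsto(y(z),t(z))$ from
$Z$ to $\widehat X$ such that $|h(y^i(z),v)|\le2$ for all $z\in Z$,
$i\in\{1,2\}$ and $|v|\le N$.
\end{corollary}

\begin{proof}
Fix $i$. We apply Proposition~\ref{prop:drift} with $\varepsilon=1/N$ and
\[
G=(\R/6\Z)\times\T,\qquad \psi(t)=(t,\alpha t),\qquad
\ell(v)=\big(3(v_1+v_2),\,3\alpha v_i\big).
\]
The image of $\psi$ is dense because $\alpha$ is irrational. Write $g=(a,b)$. Let
$\xi(z)\in[-1,1)$ be such that $a'(z)=a(z)-\xi(z)$ lies in $2\Z/6\Z$, and
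consider the cocycle $j(z,v)=r(z,v)-\xi(v\cdot z)+\xi(z)$. We have
\[
a'(v\cdot z)-a'(z)\equiv3(v_1+v_2)+j(z,v)\pmod 6 .
\]
So $j(z,v)$ is an integer with the parity of $v_1+v_2$, and it is congruent to
$a'(v\cdot z)-a'(z)$ modulo $3$. For $|v|\le N$, we have $|j(z,v)|<3$. In
particular $j(z,v)=\pm1$ when $|v|_1=1$, so $j(z,\cdot)$ is a height function.
It follows that $y^i(z)_v=a'(v\cdot z)\bmod 3$ defines a proper coloring with
$h(y^i(z),v)=j(z,v)$. Finally, $t_i(z)=b(z)-\alpha\xi(z)$ satisfies
$t_i(v\cdot z)=t_i(z)+\alpha\big(3v_i+j(z,v)\big)$.
\end{proof}

\begin{THEOREMI}\StatementI\end{THEOREMI}

\begin{proof}
Freeness is necessary because $\Tcal$ is aperiodic. Conversely, compose the map
of Corollary~\ref{cor:flat} with \eqref{eq:cover}, taking a constant
configuration for $w$.
\end{proof}

\section{The measure of maximal entropy}\label{sec:mme}

The order of an Ammann tiling is carried by its phase $t\in\T^2$. In this
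section, we show that the random bending of the stripes erases it.

\subsection{A unimodality lemma}

The proof of the next lemma is Sheffield's cluster swapping \cite{She05}, in the
form used in \cite{CPST21}.

\begin{lemma}\label{lem:unimodal}
Let $m<n$. Let $f$ be uniform in a non-empty set consisting of all the height
functions on $B_n$ that have prescribed values on $\partial B_n$ and prescribed
differences $f(v)-f(0)$ for $v\in B_m$. Then the numbers $p_j=\Prob(f(0)=j)$
satisfy
\[
\sum_{j\in\Z}\min(p_j,p_{j+2})=1-\max_jp_j .
\]
\end{lemma}

\begin{proof}
Let $f$ and $g$ belong to the set, with $g(0)=j$ and $f(0)=j'\ge j+4$. The
function $f-g$ takes even values and changes by at most $2$ along an edge. Let
$C$ be the connected component of $0$ in $\{f-g\ge4\}$. It contains $B_m$ and
avoids $\partial B_n$, and $f-g=2$ at the sites outside $C$ adjacent to $C$.
Hence
\[
f'=\begin{cases}f-2&\text{on }C,\\ g&\text{elsewhere,}\end{cases}
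\qquad\text{and}\qquad
g'=\begin{cases}g+2&\text{on }C,\\ f&\text{elsewhere}\end{cases}
\]
belong to the set as well. The map $(f,g)\mapsto(f',g')$ is injective, because
$C$ is the component of $0$ in $\{f'\ge g'\}$. Thus
$p_jp_{j'}\le p_{j+2}\,p_{j'-2}$. So, within the parity class that supports it,
the sequence $(p_j)$ has no internal zero and is log-concave. It is therefore
unimodal, and the identity follows.
\end{proof}

\subsection{The phase is lost}

\begin{proposition}\label{prop:weakmixing}
The system $\widehat X$ with the measure
$\widehat\mu=\mu\times\mu\times\mathrm{Haar}$ is weakly mixing.
\end{proposition}

\begin{proof}
Let $\sum_{k\in\Z^2}u_k(y)\,\ee(k\cdot t)$ be an eigenfunction with character
$\chi$. For every $k$ and $v$, we have almost surely
\begin{equation}\label{eq:eigen}
u_k(\sigma^vy)\,\ee\big(\alpha k\cdot\Phi(y,v)\big)=\chi(v)\,u_k(y).
\end{equation}
Since $\mu\times\mu$ is mixing, $u_0$ is constant and each $|u_k|$ is constant.
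Suppose that $u=u_k$ is not zero for some $k\ne0$. We may assume that $|u|=1$ and
that $k_1\ne0$. Then $\theta=\alpha k_1$ is irrational. If $\tau$ is a
$\mu$-preserving transformation of $Y$, which we let act on the coordinate $y^1$,
then \eqref{eq:eigen} gives
\begin{equation}\label{eq:ratio}
\frac{u(\tau y)}{u(y)}
=\frac{u(\sigma^v\tau y)}{u(\sigma^vy)}\;
\ee\Big(\theta\big(h(\tau y^1,v)-h(y^1,v)\big)\Big).
\end{equation}

First let $\tau$ add $1$ to every color. It commutes with the shift and preserves
$h$, so $u\circ\tau/u$ is invariant, hence constant. Since $\tau^3$ is the
identity, the function $U=u^3$ is invariant under this rotation of the colors.

Next let $\tau$ exchange two colorings of $B_n$ that agree on $\partial B_n$. It
preserves $\mu$ by the Gibbs property. Put $D_n(y)=h(y^1,(n,0))$. For $|v|\ge n$,
we have $h(\tau y^1,v)-h(y^1,v)=D_n(\tau y)-D_n(y)$. Approximating $u$ in $L^1$
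by functions of finitely many coordinates, we see that
$u(\sigma^v\tau y)/u(\sigma^vy)\to1$ in probability as $|v|\to\infty$. By
\eqref{eq:ratio}, the function $u\,\ee(-\theta D_n)$ is invariant under all these
exchanges. So $V_n=U\ee(-3\theta D_n)$ is measurable with respect to the
$\sigma$-algebra $\Ecal_n$ generated by $y^2$ and $(y^1_v)_{|v|\ge n}$.

Let $\gamma=|1-\ee(6\theta)|>0$ and $\varepsilon=\gamma/4$. Choose $m$ such that
the conditional expectation $U'$ of $U$ given $y^1|_{B_m}$ and $y^2$ satisfies
$\E|U-U'|\le\varepsilon$. The function $U'$ is invariant under the rotation of
the colors of $y^1$, so it depends only on $h(y^1,\cdot)|_{B_m}$ and $y^2$. For
$n>m$, let $\Gcal_n$ be generated by $\Ecal_n$ and $h(y^1,\cdot)|_{B_m}$. Then
$\zeta_n=U'/V_n$ is $\Gcal_n$-measurable, and
\[
\E\,|\ee(3\theta D_n)-\zeta_n|\le\varepsilon .
\]
Given $\Gcal_n$, the function $f=h(y^1,\cdot)-D_n$ on $B_n$ is distributed as in
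Lemma~\ref{lem:unimodal}, and $f(0)=-D_n$. Put $p_j=\Prob(D_n=j\mid\Gcal_n)$. The
distances from $\zeta_n$ to $\ee(3\theta j)$ and to $\ee(3\theta(j+2))$ add up to
at least $\gamma$. Therefore
\[
\gamma\big(1-\max_jp_j\big)=\gamma\sum_j\min(p_j,p_{j+2})
\le2\sum_jp_j\,|\ee(3\theta j)-\zeta_n| .
\]
Taking expectations gives $\E\max_jp_j\ge1/2$. Since
$y^1_0\equiv y^1_{(n,0)}-D_n\pmod3$, we obtain
\begin{equation}\label{eq:guess}
\E\max_{c\in\Z/3\Z}\Prob(y^1_0=c\mid\Gcal_n)\ge\tfrac12
\qquad\text{for all }n>m .
\end{equation}

On the other hand, $y^2$ is independent of $y^1$ and the tail of $\mu$ is
trivial. So the conditional law of $y^1|_{B_m}$ given $\Ecal_n$ converges almost
surely to its unconditional law. Under that law, $y^1_0$ is uniform given
$h(y^1,\cdot)|_{B_m}$. The left side of \eqref{eq:guess} thus tends to $1/3$, a
contradiction.
\end{proof}

\begin{THEOREMII}\StatementII\end{THEOREMII}

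\begin{proof}
Let $\lambda$ be the uniform product measure on $L$. By
Proposition~\ref{prop:weakmixing} and Theorem~\ref{thm:kammeyer}, the measure
$\widehat\mu$ is Bernoulli. So are $\widehat\mu\times\lambda$ and its image
$\mu_{\max}$ under \eqref{eq:cover}. The measure $\mu_{\max}$ has
$\mu\times\mu\times\lambda$ as a factor, so its entropy is at least $\log64$ by
\eqref{eq:64}.

Let $\nu$ be an invariant measure on $X$, and let $\nu'$ be its projection to
$Y^2\times L$. In the SFT of Proposition~\ref{prop:wang}, the pattern on $B_n$ is
determined by $(y,w)|_{B_n}$ and $x|_{B_{5n+3}}$. By Lemma~\ref{lem:Gamma}, the
latter takes $\exp(o(n^2))$ values. Hence $\nu$ and $\nu'$ have the same entropy.
This entropy is at most the sum of the entropies of the three marginals of
$\nu'$, which is at most $\log64$.

Suppose that equality holds. Then the marginals are $\mu$, $\mu$ and $\lambda$,
and $\nu'$ is a measure of maximal entropy of $Y^2\times L$. By the Gibbs
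property, the law of $y^1|_{B_m}$ given $(y^1_v)_{|v|\ge n}$ does not change if
we also condition on $(y^2,w)$. As $n\to\infty$, this law converges to the
marginal of $\mu$ on $B_m$, by tail triviality. So $y^1$ is independent of
$(y^2,w)$. The same argument applies to $y^2$, and thus
$\nu'=\mu\times\mu\times\lambda$.

The compact system $Y^2\times L\times\Gamma$, where $v$ acts on $\Gamma$ through
$\Phi(y,v)$, maps onto $X$. Lift $\nu$ to an invariant measure on it, and let
$\widehat\nu$ be the projection of the lift to $\widehat X\times L$. The
translates of $\widehat\nu$ by the elements of $\T^2$ are invariant measures, and
their average is the ergodic measure $\widehat\mu\times\lambda$. So almost all of
them equal $\widehat\mu\times\lambda$, and so does $\widehat\nu$. In particular,
$t$ has the Haar distribution, and $x=s(t)$ almost surely by
Lemma~\ref{lem:Gamma}. We conclude that $\nu=\mu_{\max}$.
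\end{proof}

\section{The isomorphism with a full shift}\label{sec:isomorphism}

Corollary~\ref{cor:flat} gives tilings whose height functions are almost flat. We
now write information into them, on disjoint boxes, at any rate below $\log64$.

\subsection{Writing in a box}

Let $\Fcal(n,k)$ be the set of height functions $f$ on $\Lambda_n$ such that
$f(0)=0$ and $|f|\le k$. Let $Q=Q(n,k)$ be the box $\{-k-3,\dots,n+k+2\}^2$.

\begin{lemma}\label{lem:boxes}
\leavevmode
\begin{enumerate}
\item[(i)] For every $\kappa>0$ and all large $n$, we have
$|\Fcal(n,\lfloor\kappa n\rfloor)|\ge\exp((\eta-\kappa)n^2)$.
\item[(ii)] Let $f\in\Fcal(n,k)$, and let $b$ be a height function on $Q$ with
$b(0)=0$ and $|b|\le2$. There is a height function on $Q$ which equals $f$ on
$\Lambda_n$ and $b$ on the four sides of $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The measure $\mu$ is invariant under $y\mapsto-y$, so $h(\cdot,v)$ has mean
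zero. It is ergodic for the horizontal shift and for the vertical shift. The mean
ergodic theorem gives $\E|h(y,v)|=o(n)$, uniformly for $v\in\Lambda_n$. We apply
this to a set of boundedly many points which is $\kappa n/4$-dense in
$\Lambda_n$. Since $h(y,\cdot)$ is $2$-Lipschitz, we get
$\max_{\Lambda_n}|h(y,\cdot)|\le\kappa n$ with probability tending to $1$. By the
Shannon--McMillan theorem, at least $\exp((\eta-o(1))n^2)$ colorings of
$\Lambda_n$ have this property. Each height function comes from three colorings.

(ii) Put $f^-(v)=\max_{u\in\Lambda_n}(f(u)-|v-u|_1)$ and
$f^+(v)=\min_{u\in\Lambda_n}(f(u)+|v-u|_1)$. The maximum and the minimum of
height functions of the same parity are height functions. Both $f^-$ and $f^+$
equal $f$ on $\Lambda_n$, while $f^-\le-3$ and $f^+\ge3$ on the sides of $Q$. So
$\max(f^-,\min(b,f^+))$ has the required properties.
\end{proof}

\subsection{Embedding all measures of smaller entropy}

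We treat two targets together: the system $X$, for which we put $q=27$, and the
full shift $\{0,\dots,63\}^{\Z^2}$, for which we put $q=64$. For the second
target, compare \cite{CM21}.

\begin{proposition}\label{prop:embedding}
Let $\Acal$ be a finite alphabet. For each of the two targets, there are an
invariant Borel set $Z'\subset\Free(\Acal)$ and an injective equivariant Borel
map from $Z'$ to the target, such that $\nu(Z')=1$ for every ergodic measure
$\nu$ on $\Free(\Acal)$ of entropy less than $\log64$.
\end{proposition}

\begin{proof}
\emph{Codes.} A \emph{dictionary} is a triple $(\ell,\kappa,\Wcal)$, where
$\ell\ge1$, $\kappa\in(0,\frac1{16})$ is rational,
$\Wcal\subset\Acal^{\Lambda_\ell}$, and
\begin{equation}\label{eq:dictionary}
\ell^{-2}\log(|\Wcal|+1)\le\log64-3\kappa-16\kappa\log|\Acal| .
\end{equation}
For a large multiple $n$ of $\ell$, put $k=\lfloor\kappa n\rfloor$, let
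$N=n+2k+6$ be the side of $Q$, and fix a set $S\subset\Lambda_n$ of
$\lceil15\kappa n^2\rceil$ sites. Cut $\Lambda_n$ into squares of side $\ell$. A
\emph{message} consists of an element of $\Wcal$ or a blank for each of these
squares, and a letter of $\Acal$ for each site of $S$. A \emph{content} consists
of a pattern in $\{0,\dots,q-1\}^{\Lambda_n}$ that vanishes on
$k\Z^2\cap\Lambda_n$ and, when the target is $X$, of two functions
$f^1,f^2\in\Fcal(n,k)$.

By Lemma~\ref{lem:boxes}(i) and \eqref{eq:64}, there are at least
$\exp((\log64-3\kappa)n^2)$ contents when $n$ is large. By \eqref{eq:dictionary},
there are at most that many messages. Since the dictionaries are countable, we
can fix for each of them a value of $n$ and an injection from messages to
contents, in such a way that $k\ge2$, that $n^2\ge(1-5\kappa)N^2$, and that
distinct dictionaries have distinct values of $k$.

A \emph{code} is a dictionary together with a clopen set $A\subset\Acal^{\Z^2}$
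whose translates $\sigma^vA$, $v\in Q$, are pairwise disjoint. There are
countably many codes.

\smallskip
\emph{Encoding.} Fix a code and $z\in\Free(\Acal)$. Call $u\in\Z^2$ an
\emph{anchor} if $\sigma^uz\in A$. The boxes $u+Q$ of the anchors are disjoint.
One of the squares of side $\ell$ in $u+\Lambda_n$ is \emph{legible} if $z$ shows
a pattern of $\Wcal$ on it. The sites of $\Z^2$ that lie in no legible square are
\emph{leftover}, and the sites of the sets $u+S$ are \emph{slots}. Fix an
enumeration $v_1,v_2,\dots$ of $\Z^2$. At step $i$, we match each unmatched
leftover site $p$ with $p+v_i$, provided that $p+v_i$ is an unmatched slot. The
code \emph{succeeds} on $z$ if every leftover site is eventually matched. This is
an invariant Borel condition, and it implies that there are anchors.

Suppose that the code succeeds. The message of an anchor $u$ records the pattern
of each legible square in $u+\Lambda_n$, and a blank for each other square. For
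each slot in $u+S$, it records the letter of $z$ at the site matched with that
slot, or a fixed letter if there is none. The message determines a content. We
define $w\in\{0,\dots,q-1\}^{\Z^2}$ by writing, for each anchor $u$, the pattern
of its content on $u+\Lambda_n$ and the letter $1$ on the \emph{flag}
$u+\{-k-2,\dots,-3\}^2$. We write $0$ everywhere else. When the target is the
full shift, the image of $z$ is $w$.

When the target is $X$, we also use the map $(y(z),t(z))$ given by
Corollary~\ref{cor:flat} for this $N$. Let $i\in\{1,2\}$. For each anchor $u$,
apply Lemma~\ref{lem:boxes}(ii) to the function $f^i$ of its content and to
$b=h(y^i(\sigma^uz),\cdot)$. Call the result $F$, and put
$\delta_i(u+v)=F(v)-b(v)$ for $v\in Q$. Put $\delta_i=0$ outside the boxes. Since
$\delta_i$ vanishes on the sides of each box, $h(y^i(z),\cdot)+\delta_i$ is a
height function on $\Z^2$. Let
\[
\tilde y^i_v=y^i(z)_v+\delta_i(v)\bmod 3,\qquad
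\tilde t_i=t_i(z)+\alpha\,\delta_i(0).
\]
Then $h(\tilde y^i,v)=h(y^i(z),v)+\delta_i(v)-\delta_i(0)$. Since $\delta_i$
depends equivariantly on $z$, the map $z\mapsto(\tilde y,\tilde t)\in\widehat X$
is equivariant. The image of $z$ is $(\tilde y,w,s(\tilde t))$. Note that
$h(\sigma^u\tilde y^i,\cdot)=f^i$ on $\Lambda_n$ at each anchor $u$.

Let $Z'$ be the set of points on which some code succeeds. We encode each
$z\in Z'$ with the first successful code in a fixed enumeration. This defines an
equivariant Borel map.

\smallskip
\emph{Decoding.} The flags and the squares $u+\Lambda_n$ are separated from each
other by zeros, and every square of side $k$ inside $u+\Lambda_n$ contains a
zero. So the largest squares of $1$'s in $w$ are exactly the flags. They give
$k$, hence the dictionary, and they give the anchors. The image of $z$ then gives
the contents and the messages. These determine the legible squares with their
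patterns, and therefore the leftover sites and the matching. The letters recorded
at the slots give the rest of $z$. Thus the map is injective.

\smallskip
\emph{Some code succeeds.} Let $\nu$ be ergodic with entropy less than $\log64$.
Choose $\kappa$ so small that this entropy is less than the right side of
\eqref{eq:dictionary}. The Shannon--McMillan theorem gives a dictionary
$(\ell,\kappa,\Wcal)$ whose cylinder set $[\Wcal]$ has measure at least
$1-\kappa$. Rokhlin's lemma gives a tower of shape $Q$ and of measure more than
$1-\kappa$. If a clopen set $C$ approximates its base well enough, then
$A=C\setminus\bigcup_{0<|v|<N}\sigma^vC$ defines a code with
$N^2\nu(A)>1-\kappa$. In particular $n^2\nu(A)>1-6\kappa$.

The sets $E_u=\bigcup_{v\in\ell\Z^2\cap\Lambda_n}\sigma^{u+v}A$, for
$u\in\Lambda_\ell$, are disjoint. So one of them satisfies
$\ell^2\nu(E_u\setminus[\Wcal])\le\kappa$. We replace $A$ by $\sigma^uA$. Then
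the origin lies in a square that is not legible with probability at most
$\kappa$. Hence
\[
\nu(0\text{ is leftover})\le7\kappa<15\kappa(1-6\kappa)\le\nu(0\text{ is a slot}).
\]
By invariance of $\nu$, each step of the matching uses equal proportions of
leftover sites and of slots. So unmatched slots remain with positive probability,
and by ergodicity almost every $z$ has one. Such a point $z$ has no unmatched
leftover site, since that site and the slot would have been matched at some step.
Hence $\nu(Z')=1$.
\end{proof}

\begin{THEOREMIII}\StatementIII\end{THEOREMIII}

\begin{proof}
Let $F=\Free(\{0,\dots,63\})$. Let $X_*\subset X$ be the set of generic points of
$\mu_{\max}$, for averages over the squares $B_n$, and let $F_*\subset F$ be the
set of generic points of the uniform product measure. These are invariant Borel
sets, and each carries exactly one invariant measure. By
Theorem~\ref{thm:bernoulli} and Ornstein's theorem, they are almost Borel
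isomorphic.

Every ergodic measure on $X_0=X\setminus X_*$ or on $F_0=F\setminus F_*$ has
entropy less than $\log64$. By Proposition~\ref{prop:wang}, $X$ is a subshift
without periodic configurations. So Proposition~\ref{prop:embedding} gives an
injective equivariant Borel map from $X_0$ to the full shift, defined outside an
invariant null set. Its image lies in $F$, because it preserves stabilizers. The
preimage of $F_*$ is null, because the map preserves the entropy of each measure.
We thus obtain an injection $\phi$ from $X_0$ to $F_0$, and in the same way an
injection $\phi'$ from $F_0$ to $X_0$, each defined outside an invariant null
set.

Let $X_1\subset X_0$ and $F_1\subset F_0$ consist of the points to which the two
maps can be applied alternately for ever. The preimage of a null set under an
equivariant Borel map is null, so $X_0\setminus X_1$ and $F_0\setminus F_1$ are
null. We have $\phi(X_1)\subset F_1$ and $\phi'(F_1)\subset X_1$. The
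Cantor--Bernstein construction gives a bijection $X_1\to F_1$, which is Borel and
equivariant. This proves the first assertion.

A free ergodic action of entropy less than $\log64$ has a finite generator. So it
is isomorphic to a measure on some $\Free(\Acal)$, and by
Proposition~\ref{prop:embedding} to a measure on $X$. Conversely, every invariant
measure on $X$ is free, and every ergodic one other than $\mu_{\max}$ has entropy
less than $\log64$.
\end{proof}

\section{Open questions}\label{sec:open}

Theorem~\ref{thm:borel} holds on every orbit, whereas
Theorem~\ref{thm:isomorphism} discards null sets.

\begin{question}
Is $\Omega_\Tcal$ Borel isomorphic to $\Free(\{0,\dots,63\})$?
\end{question}

The correlations of the 3-coloring measure decay only like a power of the
distance \cite{RS23}, so those of $\mu_{\max}$ cannot decay faster.

\begin{question}
Is there an aperiodic set of Wang tiles with a unique measure of maximal entropy
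whose correlations decay exponentially?
\end{question}

Our tile set is large, because each tile carries a $7\times7$ patch of Ammann
tiles. The conservation laws of \cite{KLM26} might give a more economical way to
bend the stripes.

\begin{question}
How few tiles can an aperiodic set have if its measure of maximal entropy is
unique and Bernoulli?
\end{question}

Finally, our results are measure-theoretic, and they do not settle the
topological form of Question~\ref{q:main} in higher dimension, which is discussed
in \cite{Hoc25}.

\begin{question}
For $d\ge3$, does every non-empty strongly irreducible SFT on $\Z^d$ contain a
configuration with finite orbit?
\end{question}

\begin{thebibliography}{GJKS25}

\bibitem[Ber66]{Ber66}
R. Berger. The undecidability of the domino problem.
\emph{Mem. Amer. Math. Soc.}, 66, 1966.

\bibitem[BG13]{BG13}
M. Baake and U. Grimm. \emph{Aperiodic Order. Vol. 1}.
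Cambridge University Press, 2013.

\bibitem[BJ07]{BJ07}
C. M. Boykin and S. Jackson. Borel boundedness and the lattice rounding property.
In \emph{Advances in Logic}, Contemp. Math. 425, pages 113--126, 2007.

\bibitem[BR93]{BR93}
D. Berend and C. Radin. Are there chaotic tilings?
\emph{Comm. Math. Phys.}, 152:215--219, 1993.

\bibitem[BS94]{BS94}
R. Burton and J. E. Steif. Non-uniqueness of measures of maximal entropy for
subshifts of finite type. \emph{Ergodic Theory Dynam. Systems}, 14:213--235, 1994.

\bibitem[CM21]{CM21}
N. Chandgotia and T. Meyerovitch. Borel subsystems and ergodic universality for
compact $\Z^d$-systems via specification and beyond.
\emph{Proc. Lond. Math. Soc.}, 123, 2021. arXiv:1903.05716.

\bibitem[CPST21]{CPST21}
N. Chandgotia, R. Peled, S. Sheffield, and M. Tassy. Delocalization of uniform
graph homomorphisms from $\Z^2$ to $\Z$. \emph{Comm. Math. Phys.}, 387:621--647, 2021.

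\bibitem[CT26]{CT26}
N. Chandgotia and A. Thorat. Finitely dependent processes on subshifts, 2026.
arXiv:2605.02226.

\bibitem[DGG17]{DGG17}
B. Durand, G. Gamard, and A. Grandjean. Aperiodic tilings and entropy.
\emph{Theoret. Comput. Sci.}, 666:36--47, 2017.

\bibitem[GJKS25]{GJKS25}
S. Gao, S. Jackson, E. Krohne, and B. Seward. Continuous combinatorics of abelian
group actions. \emph{Mem. Amer. Math. Soc.}, 2025.

\bibitem[GS21]{GS21}
S. Gangloff and M. Sablik. Quantified block gluing for multidimensional subshifts
of finite type: aperiodicity and entropy. \emph{J. Anal. Math.}, 144, 2021.
arXiv:1706.01627.

\bibitem[Hoc13]{Hoc13}
M. Hochman. Isomorphism and embedding of Borel systems on full sets.
\emph{Acta Appl. Math.}, 126:187--201, 2013.

\bibitem[Hoc25]{Hoc25}
M. Hochman. Irreducibility and periodicity in $\Z^2$ symbolic systems.
\emph{Discrete Anal.}, Paper No. 17, 2025.

\bibitem[Hof11]{Hof11}
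C. Hoffman. Subshifts of finite type which have completely positive entropy.
\emph{Discrete Contin. Dyn. Syst.}, 29, 2011. arXiv:1201.0430.

\bibitem[Kam92]{Kam92}
J. W. Kammeyer. A classification of the isometric extensions of a
multidimensional Bernoulli shift. \emph{Ergodic Theory Dynam. Systems},
12:267--282, 1992.

\bibitem[Kar96]{Kar96}
J. Kari. A small aperiodic set of Wang tiles.
\emph{Discrete Math.}, 160:259--264, 1996.

\bibitem[KLM26]{KLM26}
J. Kari, S. Labb\'e, and P. Mostert. An aperiodic set of Wang tiles for every
quadratic irrational, 2026. arXiv:2606.24693.

\bibitem[KST99]{KST99}
A. S. Kechris, S. Solecki, and S. Todorcevic. Borel chromatic numbers.
\emph{Adv. Math.}, 141:1--44, 1999.

\bibitem[KW72]{KW72}
Y. Katznelson and B. Weiss. Commuting measure-preserving transformations.
\emph{Israel J. Math.}, 12:161--173, 1972.

\bibitem[Lab25a]{Lab25a}
S. Labb\'e. Metallic mean Wang tiles I: self-similarity, aperiodicity and
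minimality. \emph{Forum Math. Sigma}, 13:e133, 2025.

\bibitem[Lab25b]{Lab25b}
S. Labb\'e. Metallic mean Wang tiles II: the dynamics of an aperiodic computer
chip. \emph{Forum Math. Sigma}, 13:e155, 2025.

\bibitem[Lie67]{Lie67}
E. H. Lieb. Residual entropy of square ice. \emph{Phys. Rev.}, 162:162--172, 1967.

\bibitem[Lig03]{Lig03}
S. J. Lightwood. Morphisms from non-periodic $\Z^2$ subshifts I: constructing
embeddings from homomorphisms. \emph{Ergodic Theory Dynam. Systems},
23:587--609, 2003.

\bibitem[Moz89]{Moz89}
S. Mozes. Tilings, substitution systems and dynamical systems generated by them.
\emph{J. Analyse Math.}, 53:139--186, 1989.

\bibitem[OW87]{OW87}
D. S. Ornstein and B. Weiss. Entropy and isomorphism theorems for actions of
amenable groups. \emph{J. Analyse Math.}, 48:1--141, 1987.

\bibitem[R\c{S}01]{RS01}
E. A. Robinson, Jr. and A. A. \c{S}ahin. Modeling ergodic, measure preserving
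actions on $\Z^d$ shifts of finite type. \emph{Monatsh. Math.}, 132:237--253, 2001.

\bibitem[RS23]{RS23}
G. Ray and Y. Spinka. Proper 3-colorings of $\Z^2$ are Bernoulli.
\emph{Ergodic Theory Dynam. Systems}, 43, 2023. arXiv:2004.00028.

\bibitem[Rud78]{Rud78}
D. J. Rudolph. Classifying the isometric extensions of a Bernoulli shift.
\emph{J. Analyse Math.}, 34:36--60, 1978.

\bibitem[Rud79]{Rud79}
D. J. Rudolph. Smooth orbit equivalence of ergodic $\R^d$ actions, $d\ge2$.
\emph{Trans. Amer. Math. Soc.}, 253:291--302, 1979.

\bibitem[She05]{She05}
S. Sheffield. Random surfaces. \emph{Ast\'erisque}, 304, 2005.

\bibitem[Slu23]{Slu23}
K. Slutsky. Katok's special representation theorem for multidimensional Borel
flows, 2023. arXiv:2302.11088.

\bibitem[ST16]{ST16}
B. Seward and R. D. Tucker-Drob. Borel structurability on the 2-shift of
countable groups. \emph{Ann. Pure Appl. Logic}, 167:1--21, 2016.

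\end{thebibliography}

\end{document}
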